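\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{On the Quenched Invariance Principle and Condition $(T)$\\ for Random Walk in Mixing Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
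\maketitle

\begin{abstract}
We prove a quenched invariance principle, with non-degenerate covariance, for ballistic random walks in uniformly elliptic mixing environments on $\Z^d$, $d\ge2$. The walk is assumed to satisfy a polynomial exit estimate on one finite set, and the dependence in the environment need only decay polynomially. For strong mixing environments, this removes the relation between the mixing rate and the ellipticity constant required in the annealed theorems of Guerra and of Guerra, Valle and Vares. We also prove that Sznitman's conditions $(T')$ and $(T)$ are equivalent in this setting, a question left open by the latter authors.
\end{abstract}

\section{Introduction}

A random walk in random environment (RWRE) is a Markov chain on $\Z^d$ whose transition probabilities are drawn at random and then frozen. When the walk has a preferred direction, one expects a non-zero velocity and Gaussian fluctuations. The second statement has an annealed form, in which one averages over the environment, and a stronger quenched form, which concerns almost every fixed environment. This article proves the quenched form for mixing environments in every dimension $d\ge2$.

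For uniformly elliptic i.i.d.\ environments, the theory rests on the regeneration times of Sznitman and Zerner \cite{SZ99}. Sznitman \cite{Sz00,Sz01,Sz02} introduced conditions $(T)$ and $(T')$ and derived the annealed invariance principle by renormalization. The quenched principle is due to Berger and Zeitouni \cite{BZ08} and to Rassoul-Agha and Sepp\"al\"ainen \cite{RS09}. Berger, Drewitz and Ram\'{\i}rez \cite{BDR14} showed that a polynomial condition implies $(T')$, and Guerra and Ram\'{\i}rez \cite{GR20} that $(T')$ implies $(T)$. The recent preprint \cite{OAI26} obtains a non-zero velocity from directional transience alone.

In a mixing environment the Sznitman--Zerner times no longer cut the path into independent pieces. Comets and Zeitouni \cite{CZ04,CZ05} introduced approximate regeneration times and proved annealed limit theorems under Kalikow-type and moment assumptions; see also \cite{RA03,Guo14} for laws of large numbers. Guerra \cite{Gu19} proved the annealed invariance principle under $(T)$ for Markov fields whose exponential mixing rate $g$ and ellipticity constant $\kappa$ satisfy $g>18\log(1/\kappa)$. Guerra, Valle and Vares \cite{GVV} relaxed this to $g>2\log(1/\kappa)$, and replaced $(T)$ by a polynomial condition of degree greater than $9d$. They showed that this condition is equivalent to $(T')$, and recorded its equivalence with $(T)$ as open. Guerra's preprint \cite{Gu20} lowers the degree needed for $(T')$ to $d-1$. We know of no earlier quenched invariance principle for this class of environments.

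We now fix the notation. Let $d\ge2$ and $\kappa\in(0,1/(4d)]$. An environment $\omega$ assigns to each $x\in\Z^d$ a probability vector $(\omega(x,e))_{|e|=1}$ with all entries at least $2\kappa$. Its law $\PP$ is always assumed to be translation invariant, and $\mathfrak F_A=\sigma(\omega(x,\cdot):x\in A)$. Under the \emph{quenched law} $P_{x,\omega}$, the chain $(X_n)$ starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega(y,e)$. The \emph{annealed law} is $P_x=\PP\otimes P_{x,\omega}$. We write $|\cdot|$ for the Euclidean norm, $B(x,r)=\{y\in\Z^d:|y-x|<r\}$ and $B(r)=B(0,r)$. The exit and entrance times of a set $A$ are $T_A$ and $H_A$.

\begin{definition}
Let $\alpha>2d$. Condition \textbf{(M)}$_\alpha$ holds if there are $C_0,r_0\ge1$ such that, for all finite $A,B\subset\Z^d$ with $\dist(A,B)\ge r_0$, and all $E\in\mathfrak F_A$ and $F\in\mathfrak F_B$,
\begin{equation}\label{mix}
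e^{-\Psi(A,B)}\,\PP[E]\PP[F]\le\PP[E\cap F]\le e^{\Psi(A,B)}\,\PP[E]\PP[F],
\qquad \Psi(A,B):=C_0\!\!\sum_{x\in A,\,y\in B}\!\!|x-y|^{-\alpha}.
\end{equation}
\end{definition}

No Markov property is required, so that, for instance, every environment with finite range of dependence is included.

We recall the conditions used in \cite{Gu19,GVV}. A Markov field of range $r$ satisfies \textbf{(SMG)}$_{C,g}$ if the following holds for all finite $\Delta\subset V$ with $\Delta$ at $\ell_1$-distance at least $r$ from $V^c$. For almost all boundary conditions on $V^c$ that differ only on a set $A\subset V^c$, the density of one conditional law of $\omega|_\Delta$ with respect to the other is at most
\[
\exp\Big(C\sum_{x\in\Delta,\,y\in A}e^{-g|x-y|_1}\Big).
\]
Condition \textbf{(SM)}$_{C,g}$ is the same, with the sum taken over the outer $r$-boundaries of $\Delta$ and $A$. For any $C,g>0$, each of them implies \textbf{(M)}$_\alpha$ for every $\alpha$ (Lemma \ref{SMM}).

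We turn to the ballisticity conditions. For a unit vector $\ell$ and $0<H\le R$, set
\[
U(H,R)=\{x\in B(R):|x\cdot\ell|<H\},\qquad \Pi(H,R)=P_0\big[X_{T_{U(H,R)}}\cdot\ell<H\big].
\]

\begin{definition}
For $\gamma\in(0,1]$, condition \textbf{(T)}$^\gamma_\ell$ holds if $\limsup_{H\to\infty}H^{-\gamma}\log\Pi(H,\mathfrak rH)<0$ for some $\mathfrak r\ge1$. Condition \textbf{(T)}$_\ell$ is the case $\gamma=1$, and \textbf{(T$'$)}$_\ell$ requires \textbf{(T)}$^\gamma_\ell$ for all $\gamma<1$. For $M>2d$, condition \textbf{(P)}$_{M,\ell}$ holds if
\[
\Pi(H,R)\le R^{-M}\quad\text{for some }R\ge R_*\text{ and some }H\in[4,R].
\]
Here $R_*=R_*(d,\kappa,M,\alpha,C_0,r_0)$ is a constant fixed in the proof of Proposition \ref{stretched}.
\end{definition}

These are the box forms of Sznitman's conditions. They are equivalent to the slab forms by \cite[Lemma 2.2]{Gu19} and \cite[Section 2.1]{GVV}; using a ball in place of a box only changes $\mathfrak r$. Clearly each \textbf{(T)}$^\gamma_\ell$ implies \textbf{(P)}$_{M,\ell}$. Our main result is the following.

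\begin{theorem}\label{main}
Let $d\ge2$ and $M>2d$. Assume \textbf{(M)}$_\alpha$ and \textbf{(P)}$_{M,\ell}$.
\begin{enumerate}
\item[(i)] If $\alpha>2d+1$, there are a deterministic vector $v$ with $v\cdot\ell>0$ and a deterministic positive definite matrix $\Sigma$ such that $X_n/n\to v$ $P_0$-a.s., and under $P_0$ the process
\[
\Big(\frac{X_{\lfloor nt\rfloor}-ntv}{\sqrt n}\Big)_{t\ge0}
\]
converges in law in $D([0,\infty),\R^d)$ to a Brownian motion with covariance $\Sigma$.
\item[(ii)] If $\alpha>2d+2$, the same convergence holds under $P_{0,\omega}$ for $\PP$-almost every $\omega$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{equiv}
Let $d\ge2$, $M>2d$ and $\gamma\in(0,1)$. Assume \textbf{(M)}$_\alpha$ with $\alpha>2d+1$. Then \textbf{(P)}$_{M,\ell}$, \textbf{(T)}$^\gamma_\ell$, \textbf{(T$'$)}$_\ell$ and \textbf{(T)}$_\ell$ are equivalent.
\end{theorem}

\begin{corollary}\label{cor}
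Assume \textbf{(SM)}$_{C,g}$ or \textbf{(SMG)}$_{C,g}$, with arbitrary $C,g>0$. If \textbf{(T$'$)}$_\ell$ holds, then so do \textbf{(T)}$_\ell$ and both conclusions of Theorem \ref{main}.
\end{corollary}

Thus the invariance principles of \cite{Gu19,GVV} hold with no lower bound on $g$, and they hold in almost every environment. The corollary also applies under the polynomial conditions of \cite{GVV,Gu20}, which are shown there to imply \textbf{(T$'$)}$_\ell$. We do not claim that the exponents above are optimal, and we do not address whether directional transience alone suffices.

The article is organized as follows. Section \ref{s2} derives a backtracking estimate from the polynomial condition and introduces the approximate renewal times. Section \ref{s3} shows that the increments of the walk between levels are almost independent. Section \ref{s4} deduces diffusive bounds and the non-degeneracy of the covariance. Section \ref{s5} controls traps and proves Theorems \ref{main}(i) and \ref{equiv}. Section \ref{s6} studies two walks in one environment and proves Theorem \ref{main}(ii). No earlier result on RWRE is used in the proofs; borrowed ideas are credited where they appear.

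\section{The Polynomial Condition and the Approximate Renewal Structure}\label{s2}

We first compare the mixing conditions. The next lemma shows that Corollary \ref{cor} follows from the two theorems.

\begin{lemma}\label{SMM}
Each of \textbf{(SM)}$_{C,g}$ and \textbf{(SMG)}$_{C,g}$ implies \textbf{(M)}$_\alpha$ for all $\alpha>2d$.
\end{lemma}
\begin{proof}
Let $A_1,A_2$ be finite sets at distance at least $r$. For large $n$, apply the hypothesis with $\Delta=A_1$, $V=B(n)\setminus A_2$ and $A=V^c$. In either case, the conditional probabilities of $E\in\mathfrak F_{A_1}$ under two boundary conditions have ratio at most
\[
\exp\Big(C'\sum_{x\in A_1,\,y\in A_2}e^{-g|x-y|_1}+o(1)\Big)\qquad(n\to\infty),
\]
where $C'=C(2r+1)^{2d}e^{2gr}$. Integrate one boundary condition over the whole space and the other over $F\in\mathfrak F_{A_2}$, and let $n\to\infty$.
\end{proof}

From now on we assume \textbf{(M)}$_\alpha$ with $\beta:=\alpha-2d>1$, and \textbf{(P)}$_{M,\ell}$. By a lattice symmetry we may suppose that $e_1\cdot\ell\ge1/\sqrt d$. Constants $c,C$ may change from line to line. They may depend on the model and on fixed exponents, but not on scales or levels.

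By approximation, \eqref{mix} extends to infinite sets, and to non-negative functions in place of indicators. We shall often use the bound
\begin{equation}\label{psib}
\Psi(A,B)\le C|A|\dist(A,B)^{d-\alpha}.
\end{equation}
In particular, if $R$ is large and the events $E_1,\dots,E_k$ depend on balls of radius $R$ at mutual distance at least $R$, then
\begin{equation}\label{balls}
\PP[E_1\cap\dots\cap E_k]\le 2^k\,\PP[E_1]\cdots\PP[E_k].
\end{equation}

\subsection{On the Polynomial Condition}

For $0<a\le1/(2\sqrt d)$ put
\[
f_a(x)=x\cdot\ell-a|x|.
\]
This function is superadditive: $f_a(x+y)\ge f_a(x)+f_a(y)$. Its Lipschitz constant is less than $2$, and $f_a(e_1)\ge1/(2\sqrt d)$. A lower bound on $f_a(X_n)$ controls backward and lateral displacements together.

For $2\le h\le R$, say that the walk makes a \emph{wrong exit} if $X-X_0$ leaves $\{x\in B(R):-4h<f_a(x)<h\}$ at a point where $f_a<h$. Let $p(a,h,R)$ be the $P_0$-probability of this event. The next lemma uses a comparison with a birth and death chain, as in \cite{Sz02,BDR14}.

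\begin{lemma}\label{step}
Let $\eta\in(0,1/3)$. There are $c_1\in(0,1)$ and $R_1'$, depending only on $\eta,d,\kappa,\alpha,C_0,r_0$, with the following property. Let $R_1'\le R\le N$ and $b,t>0$, and put $t'=c_1t^2b/(hR)$. If
\[
p(a,h,R)\le e^{-t},\qquad N^d\le e^{(1-3\eta)t},\qquad t'\ge t,
\]
then $P_0\big[\min_{n\le T_{B(N)}}f_a(X_n)\le-b\big]\le e^{-t'}$.
\end{lemma}
\begin{proof}
In this proof constants depend only on the listed parameters. Walking straight in direction $-e_1$ gives a wrong exit within $Ch$ steps, so $t\le Ch\le CR$. Also $t\ge d\log R_1'$ is large. For a small $\theta>0$ to be chosen, set
\[
c_1=\eta\theta/4,\qquad\delta=e^{-\eta t},\qquad m=\lfloor\theta tb/(hR)\rfloor,\qquad k=\lfloor b/(5h)\rfloor.
\]
The inequalities $t'\ge t$ and $t\le CR$ give, for small $\theta$,
\begin{equation}\label{par}
\frac{\theta tb}{2hR}\le m\le\frac{C\theta b}{h},\qquad\frac bh\ge\frac1{C\theta},\qquad k\ge\frac b{10h}.
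\end{equation}

Call a site $x$ \emph{bad} if the $P_{x,\omega}$-probability of a wrong exit exceeds $\delta$. This event depends on $B(x,R)$ and has probability at most $e^{-(1-\eta)t}$. By \eqref{balls}, the probability that $B(11N)$ contains $m$ bad sites at mutual distance at least $3R$ is at most
\[
(CN^de^{-(1-\eta)t})^m\le e^{-\eta tm}.
\]
Fix an environment in which it does not. Then all bad sites of $B(11N)$ lie in at most $m$ balls of radius $3R$.

The walk cannot jump over the layers $\mathcal V_j=\{x:5jh\le f_a(x)<5jh+2\}$, $j\in\Z$. Call $j$ \emph{spoiled} if $\mathcal V_j\cap B(N)$ comes within distance $10R$ of a bad site. There are at most $CmR/h$ spoiled indices. For $x\in\mathcal V_j\cap B(N)$, put $p^+(x)=P_{x,\omega}[H_{\mathcal V_{j+1}}<H_{\mathcal V_{j-1}}]$. Walking in direction $e_1$ shows that $p^+(x)\ge e^{-Ch}$. By superadditivity, five consecutive exits that are not wrong lead to $\mathcal V_{j+1}$ before $\mathcal V_{j-1}$. Hence $p^+(x)\ge1-5\delta$ if $j$ is not spoiled. Thus $1-p^+(x)\le\rho_jp^+(x)$, where $\rho_j=e^{Ch}$ for spoiled $j$ and $\rho_j=10\delta\le1$ otherwise.

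Put $\varphi(j)=\sum_{j\le i\le N}\prod_{-k<i'\le i}\rho_{i'}$ for $j\ge-k$. Record the index of the layer each time the walk reaches a layer different from the last one visited. Stop when the index is $-k$ or when the visit occurs outside $B(N)$. Along this sequence $\varphi$ is a non-negative supermartingale, and $\varphi(-k)\ge1$. Since $1/\delta\le e^{Ch}$, the quenched probability of the event in the lemma is at most
\[
\varphi(0)\le(N+1)e^{CmR}(10\delta)^k\le\exp\Big(t+\frac{C\theta tb}{h}-\frac{\eta tb}{20h}\Big).
\]
By \eqref{par}, this is at most $e^{-\eta tm}$ if $\theta$ is small. Finally, $2e^{-\eta tm}\le e^{-\eta tm/2}\le e^{-t'}$.
\end{proof}

\begin{proposition}\label{stretched}
There is $a\in(0,1/(4\sqrt d))$ such that, for each $\gamma<1$ and all large $b$,
\begin{equation}\label{back}
P_0\Big[\inf_{n\ge0}f_{2a}(X_n)\le-b\Big]\le e^{-b^\gamma}.
\end{equation}
\end{proposition}
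\begin{proof}
Let $\chi=1+M/(2d)\in(2,M/d)$, and define $\eta$ by $1-3\eta=\chi d/M$. Put $c_2=c_1/(16\sqrt d)$. With $H,R$ as in \textbf{(P)}$_{M,\ell}$, set $R_0=R$, $a_0=H/(4\sqrt dR)$, $h_0=H/2$ and $t_0=M\log R$. For $k\ge1$ set
\[
R_k=R^{\chi^k},\qquad a_k=\tfrac12a_0(1+2^{-k}),\qquad h_k=2^{-k-2}a_0R_k,\qquad t_k=c_2^{-1}R^{\chi^k-2^k}.
\]
Then $h_{k+1}/h_k\ge R_{k+1}/(16\sqrt dR_k)$. Choose $R_*\ge R_1'$ so large that, for $R\ge R_*$, the sequences $(h_k)$ and $(t_k)$ increase, $t_0\ge1/c_2$, and $t_k\ge M\log R_k$ for all $k$.

We claim that $p(a_k,h_k,R_k)\le e^{-t_k}$. Up to time $T_{U(H,R)}$ we have $a_0|X_n|\le H/2$. Hence $p(a_0,h_0,R_0)\le\Pi(H,R)$, which is the case $k=0$. Given the claim for $k$, Lemma \ref{step} applies with $N=R_{k+1}$ and $b=h_{k+1}$, since
\[
t'\ge c_2t_k^2R_{k+1}/R_k^2\ge t_{k+1}\ge t_k.
\]
Suppose that $f_{a_k}(X_n)>-h_{k+1}$ for all $n\le T_{B(R_{k+1})}$. Then the same holds for $f_{a_{k+1}}$, and at the exit point
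\[
f_{a_{k+1}}\ge-h_{k+1}+(a_k-a_{k+1})R_{k+1}=h_{k+1}.
\]
So there is no wrong exit at scale $k+1$, and the claim follows.

For large $N$, choose $k$ with $R_{k+1}\le N<R_{k+2}$ and apply Lemma \ref{step} at scale $k$ with $b=a_0N/20$. Here $t'\ge cNR^{-2^{k+1}}=N^{1-o(1)}$, because $\chi>2$. The hypotheses hold since $N^c\le t_k\le C\sqrt N$. Therefore
\begin{equation}\label{local}
P_0\Big[\min_{n\le T_{B(N)}}f_{a_0/2}(X_n)\le-a_0N/20\Big]\le\exp(-N^{1-o(1)}).
\end{equation}
For each $i\ge0$, discard the event in \eqref{local} with $N=2^ib$. Discard also the same event with $N=2^{i+2}b$ for the increments of the walk after time $T_{B(2^ib)}$. Summing over the possible exit points, the total discarded probability is at most $\exp(-b^{1-o(1)})$. On what remains, $f_{a_0/4}(X_n)>-b/2$ for $n\le T_{B(b)}$, and for $T_{B(2^ib)}\le n\le T_{B(2^{i+1}b)}$ superadditivity gives
\[
f_{a_0/4}(X_n)\ge a_02^ib\Big(-\frac1{20}+\frac14-\frac4{20}\Big)=0.
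\]
Take $a=a_0/8$.
\end{proof}

We keep this value of $a$ for the rest of the article.

\subsection{Approximate Renewal Structure}

We use a variant of the construction of Comets and Zeitouni \cite{CZ04}. Each step receives a label. From $x$, the walk makes a \emph{forced} step $e_1$ with probability $\kappa$, and an \emph{unforced} step $e$ with probability $\omega(x,e)-\kappa\one_{\{e=e_1\}}\ge\kappa$. From now on paths carry these labels. The quenched probability $q_\omega(\pi)$ of a finite path $\pi$ depends on the environment only at the sites from which $\pi$ makes unforced steps.

The cone $\cC=\{x\in\Z^d:f_a(x)\ge0\}$ satisfies $\cC+\cC\subset\cC$. Let $\cD$ be the set of paths from $0$ that never leave $\cC$. By \eqref{back}, for large $k$,
\[
P_0[\cD]\ge\kappa^kP_0\big[\inf\nolimits_nf_a(X_n)>-kf_a(e_1)\big]>0.
\]
Put $\mu=P_0[\,\cdot\,|\cD]$, and note that $\mu\le CP_0$. For integers $L\ge L_0:=\lceil\sqrt d\,r_0\rceil$, let $\cH_L=\{y:y\cdot\ell\le-L/\sqrt d\}$. Then
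\begin{equation}\label{psiL}
\psi(L):=\Psi(\cH_L,\cC)\le C\sum_{y\in\cC}(L+a|y|)^{d-\alpha}\le CL^{-\beta}.
\end{equation}

For real $h\ge0$ let $T_h=\inf\{n:X_n\cdot\ell\ge h\}$. It is a.s.\ finite, by \eqref{back} and because the walk is unbounded. A time $n$ is a \emph{record} if $X_k\cdot\ell<X_n\cdot\ell$ for all $k<n$. A time $n\ge L$ is an \emph{$L$-renewal} if $n-L$ is a record, the next $L$ steps are forced, and $X_{n+\cdot}-X_n\in\cD$. Every $L$-renewal is a record. Let $\sigma_h$ be the first $L$-renewal that is at least $T_h+L$. Let $\tau_0=0$, and let $\tau_{k+1}$ be the first $L$-renewal that is at least $\tau_k+L$.

Call a non-decreasing family $(\xi_N)_{N\ge1}$ of non-negative random variables \emph{tame} if $P_0[\xi_N>N^\epsilon]=O(N^{-p})$ for all $\epsilon,p>0$. In that case $\|\xi_N\|_p=O(N^\epsilon)$ for all $\epsilon$ and $p$, since $P_0[\xi_N>s]\le P_0[\xi_{s^{1/\epsilon}}>s]$ for $s\ge N^\epsilon$.

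The arguments of Sections \ref{s3} and \ref{s4} will be used twice, first for $Y_n=X_n$ and then for $Y_n=(X_n,n)$. In either case set, with $h$ an integer,
\[
W_h=Y_{T_h},\qquad O_N=\max_{0\le h<N}\ \max_{T_h\le n\le T_{h+1}}|Y_n-W_h|.
\]

\begin{lemma}\label{tame}
The family $D_N=\sup\{-f_{2a}(X_n-X_k):k\le T_N,\ n\ge k\}$ is tame. For $Y=X$, the family $O_N$ is tame.
\end{lemma}
\begin{proof}
If $\inf_nf_{2a}(X_n)>-N$, the walk stays in $B(CN)$ up to time $T_N$. Apply the quenched Markov property at the first visit to each site of this ball, average, and use \eqref{back}. This proves the first claim. For $T_h\le n\le T_{h+1}$ we have $(X_n-X_{T_h})\cdot\ell\le2$, so $2aO_N\le2+D_N$.
\end{proof}

\begin{lemma}\label{gap}
Let $\epsilon\in(0,1/4)$ and $p>0$. Uniformly over $0\le h\le N$ and over $L\ge L_0$ with $\kappa^{-L}\le N^\epsilon$,
\[
P_0\big[\sigma_h>T_{h+N^{4\epsilon}}\big]\le CN^{-p}.
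\]
In particular, all $\sigma_h$ and $\tau_k$ are a.s.\ finite.
\end{lemma}
\begin{proof}
Let $N$ be large, $b=\lceil N^\epsilon\rceil$ and $h_j=h+jb$. Let $A_j$ be the event that the $L$ steps after $T_{h_j}$ are forced and that the walk then stays in $X_{T_{h_j}+L}+\cC$ up to time $T_{h_{j+1}}$. It is determined by the path up to $T_{h_{j+1}}$. The weight of the path up to $T_{h_j}$ depends only on sites in $\{y:y\cdot\ell<h_j\}$. So by \eqref{mix}, the conditional probability of $A_j$ given that path is at least $\kappa^Le^{-\psi(L)}P_0[\cD]\ge cN^{-\epsilon}$. Hence some $A_j$ with $j<N^{2\epsilon}$ occurs, except with probability $e^{-cN^\epsilon}$.

Suppose that such an $A_j$ occurs and that $D_{2N}\le ab/4$. For $n\ge T_{h_{j+1}}$, the vector $y=X_n-X_{T_{h_j}+L}$ satisfies $y\cdot\ell\ge b-L-1-D_{2N}\ge b/2$. Therefore $f_a(y)=f_{2a}(y)+a|y|\ge0$, and $T_{h_j}+L$ is an $L$-renewal. Lemma \ref{tame} completes the proof.
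\end{proof}

\subsubsection{General Proof Strategy}
On scale $m$ one can afford to wait for an $L$-renewal with $L=c\log m$. The resulting decoupling error is of order
\[
\eps_m:=(\log m)^{-\beta}.
\]
This error is far too large to be paid at every renewal. We pay it only once per dyadic scale, which is possible because $\sum_k\eps_{2^k}<\infty$. For the quenched theorem we cut the path into only about $1/\eps_m$ blocks, and show that two walks in the same environment are far apart at the start of most blocks.

\section{On the Almost Independence of the Increments}\label{s3}

Let $X'$ be a second walk from $0$, conditionally independent of $X$ given $\omega$. Objects attached to it carry a prime. We write $P$ and $E$ for the joint annealed law and expectation. Let $\cG_h$ be generated by the stopped paths $X_{[0,T_h]}$ and $X'_{[0,T'_h]}$.

Let $\sigma$ be one of the times $\sigma_h$ or $\tau_k$, $k\ge1$, and put $\widehat X=X_{\sigma+\cdot}-X_\sigma$. Let $\pi$ be a possible value of $X_{[0,\sigma]}$, with endpoint $x$. Then $X_{[0,\sigma]}=\pi$ if and only if $X$ begins with $\pi$ and afterwards stays in $x+\cC$. Indeed, since $\cC+\cC\subset\cC$, for such a continuation $\pi$ alone decides which earlier times are renewals. Consequently, for every finite path $\pi'$ from $0$ and every measurable $\mathcal A\subset\cD$,
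\begin{equation}\label{fact}
P\big[X_{[0,\sigma]}=\pi,\ X'\text{ begins with }\pi',\ \widehat X\in\mathcal A\big]
=\EE\big[q_\omega(\pi)\,q_\omega(\pi')\,P_{x,\omega}[X-x\in\mathcal A]\big].
\end{equation}
The first factor on the right is $\mathfrak F_{x+\cH_L}$-measurable, and the last is $\mathfrak F_{x+\cC}$-measurable.

Take $\pi'$ of length zero, apply \eqref{mix}, and divide by the same identity for $\mathcal A=\cD$. Since $\pi$ also decides whether $X\in\cD$, we obtain
\begin{equation}\label{fixedL}
\mu\big[X_{\tau_k+\cdot}-X_{\tau_k}\in\cdot\,\big|\,X_{[0,\tau_k]}\big]\ge e^{-2\psi(L)}\mu.
\end{equation}
Estimates of this kind appear in \cite{Guo14} and \cite[Proposition 3.1]{Gu19}. We need a version indexed by levels. Write $\widehat W$ for the process $W$ built from $\widehat X$.

\begin{proposition}\label{decouple}
Suppose that $O_N$ is tame. Let $m$ be a large integer, $L=\lfloor\log m/(50\log(1/\kappa))\rfloor$ and $\sigma=\sigma_h$, where $0\le h\le m^3$ is an integer. Then
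\begin{equation}\label{law}
(1-C\eps_m)\,\mu\le P[\widehat X\in\cdot\,|\cG_h]\le(1+C\eps_m)\,\mu.
\end{equation}
Moreover, for every $p\ge1$,
\begin{equation}\label{err}
\Big\|\,|X_\sigma-X_{T_h}|+\max_{n\le m}|W_{h+n}-W_h-\widehat W_n|\,\Big\|_p\le Cm^{1/10}.
\end{equation}
\end{proposition}
\begin{proof}
In \eqref{fact}, let $\pi'$ be a value of $X'_{[0,T'_h]}$. Its weight depends only on sites in $\{y:y\cdot\ell<h\}\subset x+\cH_L$. As above, the conditional law of $\widehat X$ given $(\pi,\pi')$ lies between $e^{-2\psi(L)}\mu$ and $e^{2\psi(L)}\mu$. Now \eqref{psiL} gives \eqref{law}.

Let $\epsilon=1/150$ and $N\ge m^3$, so that $\kappa^{-L}\le N^\epsilon$. Since $\sigma$ is a record, $\widehat X$ first reaches level $n$ when $X$ first reaches level $X_\sigma\cdot\ell+n$. Thus, on $\{\sigma\le T_{h+N^{4\epsilon}}\}$, the variable in \eqref{err} is at most $CN^{4\epsilon}O_{4N}$. By Lemma \ref{gap} and tameness, for every $p'$ it exceeds $CN^{5\epsilon}$ with probability $O(N^{-p'})$. This holds for all $N\ge m^3$, and $(m^3)^{5\epsilon}=m^{1/10}$. Integrating the tail gives \eqref{err}.
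\end{proof}

\section{Preliminary Estimates: The Hitting Positions are Diffusive}\label{s4}

The doubling argument below adapts Ibragimov's method for $\rho$-mixing sequences \cite{Ib75}. Let $\Gamma_m$ be the covariance matrix of $W_m$ under $P_0$.

\begin{proposition}\label{diff}
Suppose that $O_N$ is tame. Then $\Gamma_m/m$ converges to a matrix $\Gamma$. There is a vector $w$ such that, for $m\ge2$, $0\le h\le m^3$, $p\ge1$ and $\xi=W_{h+m}-W_h-mw$,
\begin{gather}
\big\|E[\xi|\cG_h]\big\|_1+\big|E_\mu[W_m-mw]\big|\le C\eps_m\sqrt m,\label{m1}\\
\big\|E[\xi\otimes\xi|\cG_h]-\Gamma_m\big\|_1\le C\eps_mm,\label{m2}\\
\Big\|\max_{n\le m}|W_{h+n}-W_h-nw|\Big\|_p\le C\sqrt m.\label{mp}
\end{gather}
Let $W^{(n)}$ be the polygonal path with $W^{(n)}(h/n)=(W_h-hw)/\sqrt n$. Under both $P_0$ and $\mu$, it converges in law to a Brownian motion with covariance $\Gamma$.
\end{proposition}
\begin{proof}
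Fix a unit vector $\lambda$. Put $S_n=\lambda\cdot W_n$, $s_n=E[S_n]$ and $V_n=\Var S_n$. All moments are finite, since $|W_n|\le nO_n$. Bounded values of $m$ can therefore be absorbed in the constants.

\emph{Step 1: approximate additivity.} For $n\le m$ and $h\le m^3$, let $\Delta=S_{h+n}-S_h-s_n$ and $\widehat\Delta=\lambda\cdot\widehat W_n-s_n$. Let $\widetilde\Delta$ be the variable $\widehat\Delta$ for $h=0$. By Proposition \ref{decouple},
\[
\|\Delta-\widehat\Delta\|_p+\|S_n-s_n-\widetilde\Delta\|_p\le Cm^{1/10},
\]
and the conditional law of $\widehat\Delta$ given $\cG_h$ is within a factor $1\pm C\eps_m$ of the law of $\widetilde\Delta$. Using $m^{1/10}\sqrt V\le\eps_mV+Cm^{1/4}$, we get
\begin{equation}\label{cond}
\big\|E[\Delta|\cG_h]\big\|_2\le C(\eps_m\sqrt{V_n}+m^{1/10}),\qquad
\big\|E[\Delta^2|\cG_h]-V_n\big\|_1\le C(\eps_mV_n+m^{1/4}).
\end{equation}
Since $V_{h+n}=V_h+\Var\Delta+2E\big[(S_h-s_h)E[\Delta|\cG_h]\big]$, it follows that for $h,n\le m$,
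\begin{align}
|s_{h+n}-s_h-s_n|&\le C(\eps_m\sqrt{V_n}+m^{1/10}),\label{adds}\\
|V_{h+n}-V_h-V_n|&\le C\eps_m(V_h+V_n)+Cm^{1/4}.\label{addV}
\end{align}

\emph{Step 2: the first two moments.} By \eqref{addV}, the sequence $V_m^*=m+\max_{n\le m}V_n$ satisfies $V^*_{2m}\le(2+C\eps_m)V_m^*$. As $\beta>1$, we have $\sum_{k\ge1}\eps_{2^k}<\infty$, and so $V_n\le Cn$.

We use an elementary fact. Suppose that $|x_{h+n}-x_h-x_n|\le\delta(m)$ for $h,n\le m$, and that the series below converges for each $n\ge2$. Then for some $x_*$,
\begin{equation}\label{elem}
|x_n-nx_*|\le\sum_{k\ge0}2^{-k}\delta(2^kn).
\end{equation}
Indeed, $2^{-k}x_{2^kn}$ is a Cauchy sequence in $k$, and its limit is additive in $n$.

Applied to $V_n$ with $\delta(m)=C\eps_mm$, this shows that $V_n/n$ converges. Applied to $s_n$ with $\delta(m)=C\eps_m\sqrt m$, it gives a vector $w$ with $|s_n-n\lambda\cdot w|\le C\eps_n\sqrt n$. By \eqref{cond} and polarization, we obtain the convergence of $\Gamma_m/m$, the bound \eqref{m2}, and the bound on the first term in \eqref{m1}. For the second term, take $n=m$ and note that the $\mu$-law of $S_m-s_m$ is within a factor $1\pm C\eps_m$ of the law of $\widetilde\Delta$.

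\emph{Step 3: higher moments.} Let $\nu_p(m)=\max_{n\le m}\|S_n-s_n\|_p$. We show by induction on the integer $p\ge2$ that $\nu_p(m)\le C\sqrt m$. Let $p\ge3$ and $h,n\le m$. Then $S_{h+n}-s_{h+n}$ is within $C\sqrt m$ of $(S_h-s_h)+\widehat\Delta$ in $L^p$. For $0<j<p$, the induction hypothesis gives
\[
E\big[|S_h-s_h|^j|\widehat\Delta|^{p-j}\big]\le2E\big[|S_h-s_h|^j\big]E\big[|\widetilde\Delta|^{p-j}\big]\le Cm^{p/2}.
\]
Expanding the $p$-th power, we get $\nu_p(2m)\le(5/2)^{1/p}\nu_p(m)+C\sqrt m$ for large $m$. Since $(5/2)^{1/3}<\sqrt2$, this completes the induction. By Step 1, it follows that $\|W_{h+n}-W_h-nw\|_p\le C\sqrt n$ whenever $h\le n^3$.

To prove \eqref{mp} for $h=0$, we may take $p>2$. Decompose $[0,n]$ into dyadic intervals of distinct lengths $2^j\ge m^{1/3}$ and a remainder of length at most $2m^{1/3}$. The norm in \eqref{mp} is then at most
\[
C\sum_{2^j\le m}(m2^{-j})^{1/p}2^{j/2}+Cm^{1/3}(1+\|O_m\|_p)\le C\sqrt m.
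\]
The same bound holds under $\mu\le CP_0$. Proposition \ref{decouple} extends it to all $h\le m^3$.

\emph{Step 4: convergence.} By \eqref{mp} with $p=4$, the sequence $W^{(n)}$ is tight in $C([0,\infty))$ under $P_0$. By Proposition \ref{decouple}, every limit point has independent increments, and being continuous it is Gaussian. By uniform integrability it is centred, with covariance $t\Gamma$ at time $t$. This identifies the limit. Proposition \ref{decouple} with $h=0$ transfers the convergence to $\mu$.
\end{proof}

\begin{proposition}\label{nondeg}
Let $Y_n=(X_n,n)$, and suppose that $O_N$ is tame. If $\lambda\in\R^{d+1}$ is a unit vector with $\lambda\cdot w=0$, then $\lambda\cdot\Gamma\lambda>0$.
\end{proposition}
\begin{proof}
Suppose on the contrary that $V_n/n\to0$. By \eqref{addV},
\[
\frac{V_{2n}}{2n}\ge(1-C\eps_n)\frac{V_n}n-Cn^{-3/4}.
\]
Iterating gives $0\ge V_n/(2n)-Cn^{-3/4}$ for large $n$, so that $V_n\le Cn^{1/4}$. Then \eqref{adds} and \eqref{elem} give $|s_n|\le Cn^{1/8}$, and hence $\|S_n\|_2\le Cn^{1/8}$. Using the levels that are multiples of $b=\lceil N^{5/12}\rceil$, we find
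\begin{equation}\label{small}
\Big\|\max_{n\le T_N}|\lambda\cdot Y_n|\Big\|_2\le C(N/b)^{1/2}N^{1/8}+Cb\|O_N\|_2\le CN^{0.42}.
\end{equation}

Fix $L$ with $2e^{-2\psi(L)}\ge2^{0.9}$, and put $\Xi_k=\lambda\cdot Y_{\tau_k}$. We have $\tau_{j+1}\le\sigma_h$ for $h=\lceil X_{\tau_j}\cdot\ell\rceil$. So Lemma \ref{gap} with $4\epsilon=1/200$, and a union bound over $h\le N$, give $P_0[\tau_k>T_N]\le CN^{-p}$ for all $N\ge k^{1.01}$ and any fixed $p$. Combining this with \eqref{small}, for $N=\lceil k^{1.01}\rceil$,
\begin{equation}\label{upper}
\|\Xi_k\|_{L^2(\mu)}\le CN^{0.42}+C\sum_{j\ge0}2^jN\,\|O_{2^{j+1}N}\|_4\,P_0[\tau_k>T_{2^jN}]^{1/4}\le Ck^{0.43}.
\end{equation}

On the other hand, $\Xi_{2k}-\Xi_k$ is the variable $\Xi_k$ of the path $X_{\tau_k+\cdot}-X_{\tau_k}$. By \eqref{fixedL} and the formula $\Var\Xi=\inf_cE(\Xi-c)^2$,
\[
\Var_\mu\Xi_{2k}\ge2e^{-2\psi(L)}\Var_\mu\Xi_k.
\]
Thus $\Var_\mu\Xi_{2^j}\ge2^{0.9j}\Var_\mu\Xi_1$. In view of \eqref{upper}, $\Xi_1$ must be $\mu$-a.s.\ constant.

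Consider the path made of $2k$ unforced steps $e_1$ followed by $L$ forced steps. Consider also the path obtained from it by inserting an unforced step $e$ after the first $k$ steps. For large $k$, both stay in $\cC$ and are values of $X_{[0,\tau_1]}$. Both have positive $\mu$-probability, by \eqref{fact} and \eqref{mix}. Hence $\lambda\cdot(e,1)=0$ for each of the $2d$ steps $e$. This forces $\lambda=0$, a contradiction.
\end{proof}

\section{Estimates for the Occupation Time Tails}\label{s5}

By Lemma \ref{tame}, Proposition \ref{diff} applies to $Y=X$. Denote the resulting vector $w$ by $\bar w$. It satisfies $\bar w\cdot\ell=1$. Since $d\ge2$, we can fix a unit vector $u$ with $u\cdot\bar w=0$. Note that $u$ and $\ell$ are linearly independent.

\subsection{Renormalization}

Let $G_\omega(x)$ be the $P_{x,\omega}$-expected number of visits to $x$. It is the inverse of the probability of never returning to $x$. We bound it by Sznitman's strategy \cite{Sz00} of escaping along the best of many parallel columns, which is also used in \cite[Section 5]{Gu19}.

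\begin{proposition}\label{green}
For all large $t$, we have $\PP[G_\omega(0)>e^t]\le\exp(-t^{11/10})$.
\end{proposition}
\begin{proof}
Let $s$ be a large integer and $\varrho=4s^4|\bar w|$. For $1\le i\le s^5$ and $0\le j\le s^6$, let $z_{i,j}$ be a lattice point closest to $4i\varrho u+js^4\bar w$. None of the balls $B(z_{i,j},\varrho)$ contains $0$. For $j<s^6$, call the pair $(i,j)$ \emph{good} if
\[
P_{z_{i,j},\omega}\big[H_{B(z_{i,j+1},s^3)}<T_{B(z_{i,j},\varrho)}\big]\ge1/2,
\]
and \emph{bad} otherwise. By \eqref{mp} and Lemma \ref{tame}, outside an event of $P_0$-probability $Cs^{-2}$ we have $\max_{h\le s^4}|X_{T_h}-h\bar w|\le s^3/2$ and $O_{s^4}\le s^3$. Hence each pair is bad with probability at most $Cs^{-2}$.

Split the pairs into $16$ classes according to $j$ modulo $16$. Within a class, the balls are at mutual distance at least $\varrho$. By \eqref{balls}, a given class contains $s^{10}$ bad pairs with probability at most
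\[
\binom{s^{11}}{s^{10}}(Cs^{-2})^{s^{10}}\le e^{-s^{10}}.
\]
Also $z_{i,s^6}\cdot\ell\ge s^{10}/2$, so \eqref{back} bounds the annealed probability of reaching $0$ from $z_{i,s^6}$. Thus, outside an event of probability $\exp(-s^{9.95})$, there is a column $i$ with at most $16s^5$ bad pairs and with $P_{z_{i,s^6},\omega}[H_{\{0\}}=\infty]\ge1/2$.

In such an environment the walk can escape as follows. It goes to $z_{i,0}$ along a shortest path, with probability at least $e^{-Cs^9}$. If $(i,j)$ is good, it moves from $z_{i,j}$ to $B(z_{i,j+1},s^3)$ inside $B(z_{i,j},\varrho)$, and then to $z_{i,j+1}$ along a shortest path. This has probability at least $e^{-Cs^3}$. If $(i,j)$ is bad, it follows a shortest path to $z_{i,j+1}$, with probability at least $e^{-Cs^4}$. From $z_{i,s^6}$ it avoids $0$ forever. None of these moves returns to $0$, so $G_\omega(0)\le e^{Cs^9}$. Since $9.95/9>11/10$, the proposition follows.
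\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}\label{timechange}

The number $\mathcal N_x$ of visits to $x$ is dominated, under $P_{0,\omega}$, by a geometric variable of mean $G_\omega(x)$. By Proposition \ref{green}, $\sup_xE_0[\mathcal N_x^p]<\infty$ for all $p$. Hence $\max_{x\in B(N^2)}\mathcal N_x$ is tame. Let $\epsilon<1/2$ and let $N$ be large. If the spatial oscillation $O_N$ is at most $N^\epsilon$, then for all $h<N$,
\[
T_{h+1}-T_h\le CN^{d\epsilon}\max_{x\in B(N^2)}\mathcal N_x.
\]
So $O_N$ is tame for $Y_n=(X_n,n)$ as well. \emph{From now on $Y_n=(X_n,n)$.} Propositions \ref{decouple}, \ref{diff} and \ref{nondeg} apply, and $w=(\bar w,w_0)$ with $w_0\ge1$.

By \eqref{mp}, tameness and the Borel--Cantelli lemma, $P_0$-a.s.
\begin{equation}\label{as}
W_h/h\to w\qquad\text{and}\qquad O_{h+1}\le h^{1/10}\ \text{ for all large }h.
\end{equation}
Put $v=\bar w/w_0$, so that $v\cdot\ell=1/w_0>0$. Define $h(k)$ by $T_{h(k)}\le k<T_{h(k)+1}$. Then $h(k)/k\to1/w_0$ and $X_k/k\to v$. The linear map $\Lambda(x,t)=x-tv$ annihilates $w$. Hence, almost surely,
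\[
X_k-kv=\Lambda\big(W_{h(k)}-h(k)w\big)+O(k^{1/10}).
\]
Since $h(\lfloor nt\rfloor)/n\to t/w_0$ locally uniformly, the convergence of $W^{(n)}$ gives the invariance principle with $\Sigma=\Lambda\Gamma\Lambda^{\mathsf T}/w_0$. For $z\ne0$, the vector $\Lambda^{\mathsf T}z$ is non-zero and orthogonal to $w$. So $z\cdot\Sigma z>0$ by Proposition \ref{nondeg}. \qed

\subsection{Proof of Theorem \ref{equiv}}

Only the implication from \textbf{(P)}$_{M,\ell}$ to \textbf{(T)}$_\ell$ needs a proof. Let
\[
Q(b)=P_0[f_a(X_n)\le-b\text{ for some }n],\qquad\phi(b)=\min\{1,-b^{-1}\log Q(b)\}.
\]
Since $\Pi(H,2H/a)\le Q(H)$, it suffices to show that $\liminf_{b\to\infty}\phi(b)>0$.

Fix $\eta>0$ so small that $\frac{11}{10}(1-2\eta)>1$ and $(1+\eta)d<(1-2\eta)(\alpha-d)$. For large $N$ put
\[
b=N^{1-\eta},\qquad b'=N^{1-2\eta},\qquad J=\lfloor N/(b+b')\rfloor,\qquad\mathcal B=B(N^{1+\eta}/a).
\]
By \eqref{back} and Proposition \ref{green}, outside an event of probability $e^{-N}$,
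\begin{equation}\label{nice}
\inf_nf_{2a}(X_n)>-N^{1+\eta}\qquad\text{and}\qquad\max_{x\in\mathcal B}G_\omega(x)\le e^{b'}.
\end{equation}
As $a|x|=f_a(x)-f_{2a}(x)$, the first inequality shows that every visited site with $f_a\le0$ lies in $\mathcal B$. For $0\le j<J$, set $y_j=-j(b+b')$ and
\[
\mathcal S_j=\{x\in\mathcal B:y_j-b-2<f_a(x)\le y_j\},\qquad
F_j(\omega)=\sum_{x\in\mathcal S_j}P_{x,\omega}\big[f_a(X_{T_{\mathcal S_j}}-x)\le-b\big].
\]

Suppose that \eqref{nice} holds and that the walk reaches $\{f_a\le-N\}$. Let $n_j$ be the first time at which $f_a\le y_j-b-2$. Let $k_j$ be the least time such that $f_a\le y_j$ throughout $[k_j,n_j]$. These time intervals are disjoint and ordered. The walk stays in $\mathcal S_j$ during $[k_j,n_j)$, and $f_a(X_{k_j})>y_j-2$. By superadditivity, $f_a(X_{n_j}-X_{k_j})\le-b$.

Sum over all possible values of the times $k_j$ and the sites $X_{k_j}$, and use the Markov property. The expected number of visits to $x$, from any starting point, is at most $G_\omega(x)$. We obtain
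\[
Q(N)\le e^{-N}+e^{b'J}\,\EE\Big[\prod_{j<J}F_j\Big].
\]
Each $F_j$ is $\mathfrak F_{\mathcal S_j}$-measurable, and $\EE[F_j]\le|\mathcal B|Q(b)$. The sets $\mathcal S_j$ are at mutual distance at least $b'/3$. By \eqref{psib} and the choice of $\eta$, we have $\Psi(\mathcal S_j,\bigcup_{i\ne j}\mathcal S_i)\le\log2$. Since $bJ\ge N-2N^{1-\eta}$ and $b'J\le N^{1-\eta}$,
\[
Q(N)\le e^{-N}+\big(2|\mathcal B|e^{b'}Q(b)\big)^J\le2\exp\big(-N\phi(b)+4N^{1-\eta}\big).
\]
Therefore $\phi(N)\ge\phi(N^{1-\eta})-5N^{-\eta}$ for all $N\ge N_0$, provided $N_0$ is large.

Starting from any $N\ge N_0$, iterate this inequality until the argument falls in $[N_0^{1-\eta},N_0)$. For large $N_0$, the total loss is at most $10N_0^{-\eta}$. On that interval, \eqref{back} with $\gamma=1-\eta/2$ gives $\phi\ge N_0^{-\eta/2}$. Hence
\[
\inf_{N\ge N_0}\phi(N)\ge N_0^{-\eta/2}-10N_0^{-\eta}>0,
\]
which proves \textbf{(T)}$_\ell$. \qed

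\section{On Two Walks in the Same Environment}\label{s6}

In this section $\beta>2$, and in particular $\alpha-d>4$. We follow the second moment method of Bolthausen and Sznitman \cite{BS02}, which reduces the quenched theorem to an estimate for two walks. Bounds on the encounters of two walks play this role in \cite{BZ08,RS09} for i.i.d.\ environments, and in \cite{DKL08} for dynamic ones. A comparison of two walks at the hitting times of levels also appears, in the i.i.d.\ case, in \cite{OAI26}. We measure the separation by
\[
Z_h=u\cdot(X_{T_h}-X'_{T'_h}).
\]
Since $u\cdot\bar w=0$, the increments of $Z$ obey the bound \eqref{mp} without centring.

\subsection{The Two Walks Separate}

\begin{lemma}\label{sep}
There is $c_3>0$ with the following property. For each $A\ge1$ there is $s_*\ge1$ such that, for every $h$, if $s=|Z_h|\ge s_*$ and $k=\lceil A^2s^2\rceil$, then
\[
P\Big[\min_{j\le k}|Z_{h+j}|>s/2,\ |Z_{h+k}|\ge As\ \Big|\ \cG_h\Big]\ge c_3/A.
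\]
\end{lemma}
\begin{proof}
Fix an atom of $\cG_h$. By symmetry, assume that $Z_h=s$. Let $\mathcal P$ be the set of pairs $(\pi,\pi')$ of paths from $0$, each contained in $\cC$ and stopped on reaching level $k$, such that both have $O_k\le s^{1/10}$ and
\[
\min_{j\le k}u\cdot(\pi_{T_j}-\pi'_{T'_j})>-s/4,\qquad u\cdot(\pi_{T_k}-\pi'_{T'_k})>2As.
\]
By Proposition \ref{nondeg}, $\varsigma^2:=2(u,0)\cdot\Gamma(u,0)>0$. Let $\mathsf B$ be a standard real Brownian motion. By Proposition \ref{diff} and the reflection principle, as $s\to\infty$,
\[
(\mu\otimes\mu)[\mathcal P]\to P\Big[\min_{t\le A^2}\varsigma\mathsf B_t>-\tfrac14,\ \varsigma\mathsf B_{A^2}>2A\Big]
=P\Big[2<\varsigma\mathsf B_1<2+\frac1{2A}\Big]\ge\frac cA,
\]
where $c$ does not depend on $A$.

Put $x=X_{T_h}+L_0e_1$ and $x'=X'_{T'_h}+L_0e_1$. Suppose that both walks make $L_0$ forced steps and then follow $x+\pi$ and $x'+\pi'$, where $(\pi,\pi')\in\mathcal P$. For $j\le k$, the point $X_{T_{h+j}}$ is then within $Cs^{1/10}$ of $x+\pi_{T_j}$, and similarly for $X'$. So the event in the lemma occurs when $s$ is large.

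We check that the two paths are far apart. Take a point of $x+\pi$ visited during $[T_j,T_{j+1}]$ and a point of $x'+\pi'$ visited during $[T'_{j'},T'_{j'+1}]$, where the times refer to $\pi$ and $\pi'$. If $|j-j'|\ge s^{4/5}$, their $\ell$-coordinates differ by at least $s^{4/5}/2$. Otherwise their $u$-coordinates differ by at least $3s/4-Cs^{9/10}$. The path $\pi$ has at most $ks^{1/10}$ steps. So by \eqref{psib},
\[
\Psi(x+\pi,x'+\pi')\le CA^2s^{21/10}s^{-4(\alpha-d)/5}\le1
\]
for large $s$.

Apply \eqref{mix} first to the sets $\{y:y\cdot\ell<h\}$ and $(x+\cC)\cup(x'+\cC)$, and then to the two paths. The conditional probability of the prescribed continuation is at least
\[
\kappa^{2L_0}e^{-2\psi(L_0)-1}P_0[\pi]P_0[\pi']\ge c\,\mu[\pi]\mu[\pi'],
\]
again with $c$ independent of $A$. Sum over $\mathcal P$.
\end{proof}

\begin{proposition}\label{occ}
For each $\theta\in(0,1)$ and all $n,r\ge1$,
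\[
E\big[\#\{0\le h\le n:|Z_h|\le r\}\big]\le Cn\,(r/\sqrt n)^\theta.
\]
\end{proposition}
\begin{proof}
Put $p=2-\theta>1$. Choose $A\ge1$ with $c_3A^{p-1}\ge2$, and let $s_*$ be given by Lemma \ref{sep}. Define $(\cG_h)$-stopping times $0=h_0<h_1<\cdots$ as follows, writing $z_i=|Z_{h_i}|$. If $z_i<s_*$, let $h_{i+1}=h_i+1$. Otherwise let
\[
h_{i+1}=\big(h_i+\lceil A^2z_i^2\rceil\big)\wedge\inf\{h>h_i:|Z_h|\le z_i/2\}.
\]
Let $\varphi(z)=z^p\one_{\{z\ge s_*\}}$ and $\varphi_i^+=\min\{\varphi(z_{i+1}),A^p(z_i\vee s_*)^p\}$. We claim that
\begin{equation}\label{lyap}
E[\varphi_i^+|\cG_{h_i}]\ge\varphi(z_i)+c(z_i\vee s_*)^p.
\end{equation}
If $z_i\ge s_*$, Lemma \ref{sep} bounds the left side below by $c_3A^{p-1}z_i^p\ge2z_i^p$. If $z_i<s_*$, we use ellipticity. Since $u$ and $\ell$ are linearly independent, $X$ can move a large fixed distance sideways while staying below level $h_i+1$. Both walks can then go straight to that level. Hence $z_{i+1}\ge s_*$ with conditional probability at least $c$. This proves \eqref{lyap}.

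Let $I\le n$ be the last index with $h_I\le n$. The event $\{i\le I\}$ belongs to $\cG_{h_i}$, and $\varphi_i^+\le\varphi(z_{i+1})$. Summing \eqref{lyap} and using \eqref{mp},
\[
c\,E\Big[\sum_{i\le I}(z_i\vee s_*)^p\Big]\le E[\varphi_I^+]\le A^pE\Big[\max_{h\le n}(|Z_h|\vee s_*)^p\Big]\le Cn^{p/2}.
\]
If $[h_i,h_{i+1})$ contains a level with $|Z_h|\le r$, then $z_i\le2r$. In that case $h_{i+1}-h_i\le Cr^{2-p}(z_i\vee s_*)^p$. The expectation in the proposition is therefore at most $Cr^{2-p}n^{p/2}$.
\end{proof}

The increments of two separated walks are almost uncorrelated.

\begin{lemma}\label{cross}
Let $m$ be large, $h\le m^2$ and $\sqrt m\le r\le m$. Put $\xi=W_{h+m}-W_h-mw$, and define $\xi'$ in the same way from $X'$. For every $p\ge1$,
\[
E\Big[\,\big|E[\xi\otimes\xi'|\cG_h]\big|\,;\ |Z_h|>r\Big]\le Cm\big(\eps_m+(\sqrt m/r)^p\big).
\]
\end{lemma}
\begin{proof}
Put $\delta=\sqrt m/r\ge m^{-1/2}$. Take $L$, $\sigma$ and $\widehat X$ as in Proposition \ref{decouple}, and let $\widehat\xi=\widehat W_m-mw$. Let $\cG^*\supset\cG_h$ be generated by $X_{[0,\sigma]}$ and $X'_{[0,T'_{h+m}]}$. Let $F\in\cG^*$ be the event that
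\[
|Z_h|>r,\quad|X_\sigma-X_{T_h}|\le\frac r4,\quad T'_{h+m}-T'_h\le m^{3/2},\quad
\max_{T'_h\le n\le T'_{h+m}}|u\cdot(X'_n-X'_{T'_h})|\le\frac r4.
\]
Let $\cD^*$ be the set of paths from $0$ that stay in
\[
\cC^*=\{y\in\cC:|u\cdot y|\le r/4\ \text{ or }\ y\cdot\ell\ge2m\}.
\]
A path in $\cD\setminus\cD^*$ either has $|u\cdot X_n|>r/4$ for some $n\le T_{3m}$, or has $D_{3m}>m$. So \eqref{err}, \eqref{mp} and tameness give
\begin{equation}\label{rare}
P[\{|Z_h|>r\}\setminus F]+\mu[\cD\setminus\cD^*]\le C\delta^{2p}.
\end{equation}
We may assume that $\mu[\cD^*]\ge1/2$. Otherwise $\delta\ge c$, and the lemma follows from \eqref{mp}.

On $F$, the set $\{X'_n:T'_h\le n<T'_{h+m}\}$ has at most $m^{3/2}$ points. It lies at distance at least $r/2$ from $X_\sigma+\cC^*$. We apply \eqref{mix} to \eqref{fact}, for an atom of $\cG^*$ contained in $F$ and for $\mathcal A\subset\cD^*$. The relevant value of $\Psi$ is at most
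\[
\psi(L)+Cm^{3/2}r^{d-\alpha}\le C\eps_m.
\]
Hence there is a $\cG^*$-measurable variable $\Theta$ such that, on $F$ and for all $\mathcal A\subset\cD^*$,
\[
e^{-C\eps_m}\Theta\,\mu[\mathcal A]\le P[\widehat X\in\mathcal A|\cG^*]\le e^{C\eps_m}\Theta\,\mu[\mathcal A].
\]
Taking $\mathcal A=\cD^*$ shows that $\Theta\le4$. By \eqref{m1}, \eqref{mp} and \eqref{rare}, on $F$ we get
\[
\big|E[\widehat\xi\,\one_{\cD^*}(\widehat X)|\cG^*]\big|\le4\big|E_\mu[W_m-mw;\cD^*]\big|+C\eps_m\sqrt m\le C\sqrt m(\eps_m+\delta^p).
\]
By \eqref{law}, \eqref{err}, \eqref{rare} and H\"older's inequality,
\[
\big\|(\xi\otimes\xi')\one_{\{|Z_h|>r\}}-(\widehat\xi\otimes\xi')\one_{\cD^*}(\widehat X)\one_F\big\|_1\le Cm^{3/5}+Cm\delta^p.
\]
Since $\xi'$ is $\cG^*$-measurable, the last two bounds prove the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}

For almost every $\omega$, \eqref{as} holds $P_{0,\omega}$-a.s. By the time change of Section \ref{timechange}, it suffices to prove that $W^{(n)}$ converges in law under $P_{0,\omega}$ to a Brownian motion $\mathsf B^\Gamma$ with covariance $\Gamma$. By scaling, it is enough to work on the time interval $[0,1]$.

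Since $\beta>2$, we can choose $\vartheta\in(0,1)$ and $\eta>0$ with
\begin{equation}\label{choice}
\vartheta\beta(1/2-10\eta)>1.
\end{equation}
For large integers $k$ set
\[
m=\lfloor\exp(k^\vartheta)\rfloor,\qquad K=\lfloor1/\eps_m\rfloor,\qquad J=\lfloor K^\eta\rfloor,\qquad n=n_k=Km.
\]
Then $K\sim k^{\vartheta\beta}$ and $n_{k+1}/n_k\to1$. For $n'\le n$ we have $W^{(n')}(t)=\sqrt{n/n'}\,W^{(n)}(tn'/n)$. So convergence along $(n_k)$ implies convergence of the whole sequence.

Weak convergence in $C([0,1],\R^{d+1})$ is determined by a countable family of bounded Lipschitz functions. It therefore suffices to show, for one bounded Lipschitz function $F$, that
\begin{equation}\label{goal}
E_{0,\omega}[F(W^{(n_k)})]\to E[F(\mathsf B^\Gamma)]\qquad\PP\text{-a.s.}
\end{equation}

\emph{Step 1: smoothing.} Let $t_i=\lfloor iK/J\rfloor/K$ for $0\le i\le J$. For $y=(y_1,\dots,y_J)\in(\R^{d+1})^J$, let $\iota(y)$ be the polygonal path through $(0,0)$ and the points $(t_i,y_i)$. For $x=(x_0,\dots,x_{K-1})\in(\R^{d+1})^K$, put $y_i(x)=\sum_{j<Kt_i}x_j$ and
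\[
\Phi(x)=E\big[F\big(\iota(y(x)+\mathsf U/J)\big)\big].
\]
Here the real coordinates of $\mathsf U$ are i.i.d.\ with a fixed smooth, compactly supported density. Then $|\Phi(x)-F(\iota(y(x)))|\le C/J$. Differentiating the density shows that the partial derivatives of $\Phi$ of order $l\le3$ are bounded by $CJ^{2l}$.

Let $\xi_j=W_{(j+1)m}-W_{jm}-mw$ and $\mathbf x=(\xi_j/\sqrt n)_{j<K}$, so that $y_i(\mathbf x)=W^{(n)}(t_i)$. Define $\xi_j'$ and $\mathbf x'$ in the same way. By \eqref{mp}, for fixed $\delta>0$ and $p$,
\[
P_0\big[\|W^{(n)}-\iota(y(\mathbf x))\|_\infty>\delta\big]\le CJ^{1-p/2}.
\]
This is summable in $k$ when $p$ is large. By the Borel--Cantelli lemma and bounded convergence, $E_{0,\omega}[F(W^{(n)})-\Phi(\mathbf x)]\to0$ for almost every $\omega$.

Let $\mathbf g=(g_j)_{j<K}$ and $\mathbf g'=(g'_j)_{j<K}$ consist of independent centred Gaussian vectors with covariance $\Gamma_m/n$, independent of the walks. Since $\Gamma_m/m\to\Gamma$, the numbers $b_k=E[\Phi(\mathbf g)]$ converge to $E[F(\mathsf B^\Gamma)]$. Thus \eqref{goal} follows once we show that
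\begin{equation}\label{var}
\mathcal E_k:=\EE\big[(E_{0,\omega}[\Phi(\mathbf x)]-b_k)^2\big]=E\big[(\Phi(\mathbf x)-b_k)(\Phi(\mathbf x')-b_k)\big]
\end{equation}
is summable in $k$.

\emph{Step 2: Lindeberg replacement.} The last expectation in \eqref{var} vanishes if $(\mathbf x,\mathbf x')$ is replaced by $(\mathbf g,\mathbf g')$. We replace $(\xi_j,\xi'_j)/\sqrt n$ by $(g_j,g'_j)$ one index at a time, from $j=K-1$ down to $j=0$. At step $j$, the earlier variables are $\cG_{jm}$-measurable and the later ones are independent Gaussians. Taylor's formula therefore gives
\begin{align*}
\mathcal E_k\le CJ^6\sum_{j<K}\bigg(&\frac{\|E[\xi_j|\cG_{jm}]\|_1}{\sqrt n}+\frac{\|E[\xi_j\otimes\xi_j|\cG_{jm}]-\Gamma_m\|_1}{n}\\
&+\frac{E[|\xi_j|^3]+m^{3/2}}{n^{3/2}}+\frac{\|E[\xi_j\otimes\xi'_j|\cG_{jm}]\|_1}{n}\bigg).
\end{align*}
Here we used the symmetry between the two walks. By \eqref{m1}--\eqref{mp} and $\eps_m\le1/K$, each of the first three terms is at most $CK^{-3/2}$.

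For the fourth term take $r=\sqrt m\,K^\eta$. On $\{|Z_{jm}|>r\}$ we use Lemma \ref{cross} with $p\ge1/\eta$. On the complement we use the bound
\[
|\xi_j||\xi'_j|\le r^2+|\xi_j||\xi'_j|\one_{\{|\xi_j|\vee|\xi'_j|>r\}}
\]
together with \eqref{mp}. This gives
\[
n^{-1}\big\|E[\xi_j\otimes\xi'_j|\cG_{jm}]\big\|_1\le CK^{-2}+CK^{2\eta-1}P[|Z_{jm}|\le r].
\]
By \eqref{mp}, $\max_{i<m}|Z_{jm+i}-Z_{jm}|\le r$ except with probability $C/K$. When this holds and $|Z_{jm}|\le r$, all $m$ levels of block $j$ satisfy $|Z_h|\le2r$. Proposition \ref{occ} with $\theta=1-2\eta$ then yields
\[
\sum_{j<K}P[|Z_{jm}|\le r]\le C+CK\cdot K^{(\eta-1/2)(1-2\eta)}\le CK^{1/2+2\eta}.
\]
Altogether,
\[
\mathcal E_k\le CJ^6K^{-1/2+4\eta}\le CK^{-1/2+10\eta}.
\]
This is summable by \eqref{choice}. Hence \eqref{goal} holds, and the proof is complete. \qed

\end{document}
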